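\documentclass[reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb,mathrsfs}

\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\BMO}{\mathrm{BMO}}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}

\begin{document}

\title[The $T(1)$ theorem under H\"ormander's condition]
{The vector-valued $T(1)$ theorem under H\"ormander's condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the $T(1)$ theorem in $L^p(\R^n;X)$, for every UMD space $X$, with no
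regularity of the kernel beyond H\"ormander's integral condition. This seems to be
new even for scalar functions. Under a stronger condition, satisfied by all Dini
kernels and by all convolution kernels of H\"ormander type, the norm is at most
quadratic in the UMD constant, which is optimal. For symmetric operators that
annihilate constants it is then at most linear.
\end{abstract}

\maketitle

\section{Introduction}

The $T(1)$ theorem of David and Journ\'e \cite{DJ} was extended to functions with
values in a UMD space $X$ by Figiel \cite{Figiel}. Hyt\"onen \cite{Hyt} shortened
the proof by means of random dyadic cubes, and showed that the norm on
$L^p(\R^n;X)$ is at most $C\beta_{p,X}^2$ when the kernel is H\"older continuous
and $T(1)=T^*(1)=0$. Here $\beta_{p,X}$ is the UMD constant. The conjecture that
the square can be dropped has recently been disproved by Lorist and van Neerven
\cite{LvN}, already for the Hilbert transform. There is still room in the
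hypotheses, however. For an operator known to be bounded on $L^2$, the scalar $L^p$
theory needs only H\"ormander's integral condition \cite{Hor}, while the proofs of
the $T(1)$ theorem known to us need more. We show that H\"ormander's condition is
enough, in every UMD space.

We use the $\ell^\infty$ norm on $\R^n$. A step function is a finite linear
combination of indicators of standard dyadic cubes. An operator $T$ is initially a
bilinear form $\pair{g}{Tf}$ on step functions, with transpose $T^*$, such that
$\pair{g}{Tf}=\iint K(x,y)f(y)g(x)\ud y\ud x$ whenever $fg=0$. Let $A$ be the
least constant in the size and weak boundedness conditions
\[
 \int_{r<|x-y|\le 2r}\big(|K(x,y)|+|K(y,x)|\big)\ud x\le A,\qquad
 |\pair{1_I}{T1_I}|\le A|I|,
\]
for all $y$, all $r>0$, and all cubes $I$ for which $1_I$ is a step function. For
any cube $I$ and $y,y'\in I$, put
\[
 \Omega_j(I;y,y'):=\int_{2^{j+1}I\setminus 2^jI}
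 \big(|K(x,y)-K(x,y')|+|K(y,x)-K(y',x)|\big)\ud x,
\]
\[
 H:=\sup_I\sup_{y,y'\in I}\sum_{j\ge1}\Omega_j(I;y,y'),\qquad
 H^*:=\sup_I\sum_{j\ge1}\sup_{y,y'\in I}\Omega_j(I;y,y').
\]
Thus $H\le H^*$, and $H<\infty$ is H\"ormander's condition in both variables. It
makes $\pair{a}{T1}:=\lim_{k\to\infty}\pair{a}{T1_{[-k,k)^n}}$ well defined for
step functions $a$ with zero integral, and this gives the meaning of $T1\in\BMO$.

\begin{theorem}\label{thm:main}
Let $X$ be a UMD space and $p\in(1,\infty)$. Suppose that $A$, $H$ and
$B:=\|T1\|_{\BMO}+\|T^*1\|_{\BMO}$ are finite. Then $T$ extends to a bounded
operator on $L^p(\R^n;X)$, whose norm satisfies
\begin{enumerate}
\item[(a)] $\|T\|\le C_{n,p,X}\,(A+H+B)$;
\item[(b)] $\|T\|\le C_n\,\beta_{p,X}^2\,(A+H^*+B)$;
\item[(c)] $\|T\|\le C_n\,\beta_{p,X}\,(A+H^*)$, if $T=T^*$ and $T1=0$.
\end{enumerate}
\end{theorem}

To our knowledge, (a) is new already for scalar functions and $p=2$. Yang
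\cite{Yang} describes H\"ormander's condition as the final goal in lowering the
regularity in the $T(1)$ theorem. For kernels with
\[
 |K(x,y)-K(x,y')|+|K(y,x)-K(y',x)|\le\mu\Big(\frac{|y-y'|}{|x-y|}\Big)|x-y|^{-n},
 \qquad |x-y|\ge2|y-y'|,
\]
where $\mu$ is increasing, the best sufficient condition was for a long time
$\int_0^1\mu(t)\log^{1/2}(e/t)\ud t/t<\infty$; see \cite{DYY,GH}. Li \cite{Li} has
just reached the Dini condition $\int_0^1\mu(t)\ud t/t<\infty$ in scalar $L^2$. The
vector-valued results \cite{AMV,HNVW,Hyt} retain a positive power of the
logarithm.

Since $H^*\le C_n(A+\int_0^1\mu(t)\ud t/t)$, part (b) contains Hyt\"onen's
estimate and covers all Dini kernels in all UMD spaces. It includes the
paraproducts, with a constant $C_n$ independent of $p$, and its exponent $2$ is
optimal by \cite{LvN}. It also applies to every $L^2$-bounded convolution operator
with a H\"ormander kernel (Corollary~\ref{cor}), without the logarithmic weight
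used in \cite{HW}. Part (c) was proved by Pott and Stoica \cite{PS} for $n=1$ and
H\"older exponents greater than $1/2$. We do not know whether $H^*$ can be replaced
by $H$ in (b) and (c). Our constant in (a) involves the cotypes of $X$ and $X^*$,
and we have not tried to estimate it.

Several ingredients are borrowed. Section~\ref{sec:rep} combines Figiel's
telescoping expansion with the random cubes of Nazarov, Treil and Volberg
\cite{NTV}, in the form used in \cite{GH,Hyt}. The convex function in
Section~\ref{sec:convex} comes from Burkholder's method \cite{Burk}, which was
adapted to dyadic shifts in \cite{PS,Treil}. Lemma~\ref{lem:para} imitates the
Bellman function proof of the Carleson embedding theorem \cite{NT}, and
Lemma~\ref{lem:split} uses a variant of Gundy's decomposition \cite{Gundy}.
Grouping the scales by the size of the oscillation of the kernel, as we do for (b),
is also the mechanism in \cite{Li}. The main new steps are in
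Sections~\ref{sec:compare} and~\ref{sec:gain}. We replace the scale by a ``clock''
that measures the activity of the two test functions, and we show that
H\"ormander's condition yields a reverse H\"older estimate relative to any such
clock.

We use the following facts about UMD spaces \cite[Chapters 4 and 7]{HNVW}:
martingale transforms by predictable sequences in $[-1,1]$ have norm at most
$\beta_{p,X}$; one has $\beta_{p',X^*}=\beta_{p,X}$; and $X$ and $X^*$ have finite
cotype.

\section{The dyadic representation of an operator}\label{sec:rep}

Write $\beta=\beta_{p,X}$. Constants implicit in $\lesssim$ depend only on $n$,
unless stated otherwise. By splitting $T$ into real and imaginary parts, we may
assume real scalars. Let $f$ and $g$ be step functions with values in $X$ and
$X^*$, such that $\|f\|_p=\|g\|_{p'}=1$. After a dilation, they are constant on the
\emph{cells} $m+[0,1)^n$, $m\in\Z^n$. Put $z=(f,g)$ and
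$F(\xi,\eta)=\|\xi\|^p/p+\|\eta\|^{p'}/p'$, so that $\int F(z)=1$.

Let $\omega_0,\omega_1,\ldots$ be independent and uniform on $\{0,1\}^n$. For
$j\ge0$, let $\sD_j$ consist of the cubes $2^j(m+[0,1)^n)+\sum_{i<j}2^i\omega_i$.
We pass from $\sD_j$ to $\sD_{j-1}$ in $n$ steps, bisecting the coordinates in a
fixed order. The cubes and the intermediate rectangles are called \emph{boxes}.
They form a binary tree whose leaves are the cells.

A \emph{segment} is a pair $(L,I)$ of boxes with $I\subseteq L$. We write $f_I$
for the average on $I$, and $f_{L,I}:=f_I-f_L$. If
$L=I_0\supset I_1\supset\dots\supset I_M=I$ is the chain of all boxes from $L$ to
$I$, let
\[
 \Pi(L,I):=\sum_{m=1}^M\pair{f_{L,I_{m-1}}}{g_{I_{m-1},I_m}},\qquad
 \Pi'(L,I):=\sum_{m=1}^M\pair{f_{I_{m-1},I_m}}{g_{L,I_{m-1}}}.
\]
For boxes $I,J\subseteq Q$, let
\[
 \Theta_Q(J,I):=\pair{f_{Q,I}}{g_{Q,J}}-\Pi(Q,J)-\Pi'(Q,I).
\]
Its values on cells define a function $\Theta_Q(x,y)$ on $Q\times Q$, whose average
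on $J\times I$ is $\Theta_Q(J,I)$. Finally, if
$\sD_j\ni I_0\supset\dots\supset I_n\in\sD_{j-1}$ are the boxes containing $x$, let
\[
 p_j(x):=\sum_{m=1}^n\pair{f_{I_{m-1}}}{g_{I_{m-1},I_m}},\qquad
 p_j'(x):=\sum_{m=1}^n\pair{f_{I_{m-1},I_m}}{g_{I_{m-1}}}.
\]
The theorem will follow from this estimate in a fixed finite tree.

\begin{proposition}\label{prop:model}
Let $Q_0\in\sD_N$ and $\cN:=\int_{Q_0}F(z)$. For each box $Q\subseteq Q_0$, let
$a_Q$ be a function on $Q\times Q$ that is constant on products of cells, and put
\[
 \phi_Q(y):=\big(a_Q(\cdot,y),a_Q(y,\cdot)\big)\in L^1(Q)\oplus_1L^1(Q),\qquad
 \alpha_Q(I):=\diam\phi_Q(I).
\]
\begin{enumerate}
\item[(a)] If $\sum_{Q\supseteq I}\|\phi_Q(y)-\phi_Q(y')\|\le1$ for all boxes $I$
and $y,y'\in I$, then $\sum_Q|\iint a_Q\Theta_Q|\le C_{p,X}\cN$.
\item[(b)] If $\sum_{Q\supseteq I}\alpha_Q(I)\le1$ for all boxes $I$, then
$\sum_Q|\iint a_Q\Theta_Q|\lesssim\beta^2\cN$.
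\item[(c)] The bound in (b) improves to $\beta\cN$ if $\Theta_Q(x,y)$ is replaced by
$\Theta_Q(x,y)+\Theta_Q(y,x)$.
\item[(d)] $|\int_{Q_0}b\sum_{j=1}^Np_j|+|\int_{Q_0}b\sum_{j=1}^Np_j'|
\lesssim\beta^2\|b\|_{\BMO}\cN$.
\end{enumerate}
\end{proposition}

\begin{proof}[Deduction of Theorem~\ref{thm:main}]
For distinct $I,J\in\sD_j$ and $y\in I$, the size condition gives
$\int_J|K(x,y)|\ud x\lesssim A(1+\log^+(2^j/\dist(y,J)))$. Integrating, and using
weak boundedness if $I=J$, we get
\begin{equation}\label{eq:cubes}
 |\pair{1_J}{T1_I}|\lesssim A|I|,\qquad I,J\in\sD_j.
\end{equation}
Let $a$ be supported in $J\in\sD_j$, be constant on the cubes of $\sD_{j-1}$, and
have zero integral. Using \eqref{eq:cubes} near $J$ and H\"ormander's condition
elsewhere, we get
\begin{equation}\label{eq:atom}
 \sum_{I\in\sD_j}|\pair{a}{T1_I}|\lesssim(A+H)\|a\|_\infty|J|,\qquad
 \sum_{I\in\sD_j}\pair{a}{T1_I}=\pair{a}{T1},
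\end{equation}
and likewise for $T^*$.

Let $k(x,y):=\pair{1_c}{T1_{c'}}$ for $x\in c$, $y\in c'$, where $c,c'$ are cells.
Let $f_j,g_j$ be the conditional expectations with respect to $\sD_j$, and
\[
 \theta_j(x,y):=\pair{f_{j-1}(y)}{g_{j-1}(x)}-\pair{f_j(y)}{g_j(x)}-p_j(x)-p_j'(y),
 \qquad j\ge1.
\]
This function is constant on products of cubes of $\sD_{j-1}$ and has zero average
on products of cubes of $\sD_j$. Telescoping shows that
$\sum_{i\le j}\theta_i=\Theta_Q$ on $Q\times Q$ for $Q\in\sD_j$. Put
$t(I,J):=\iint_{J\times I}k\theta_j$ for $I,J\in\sD_j$. By \eqref{eq:cubes} and
\eqref{eq:atom},
\[
 |\pair{g_j}{Tf_j}|+\sum_{I,J\in\sD_j}|t(I,J)|\lesssim(A+H)2^{-jn}\|f\|_1\|g\|_1.
\]
Hence, with absolute convergence of the last series, uniformly in $\omega$,
\[
 \pair{g}{Tf}=\lim_{N\to\infty}\sum_{j=1}^N\big(\pair{p_j}{T1}+\pair{p_j'}{T^*1}\big)
 +\sum_{j\ge1}\sum_{I,J\in\sD_j}t(I,J).
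\]
The limit is $O(\beta^2B)$ by (d), summed over $Q_0\in\sD_N$.

Write $S\sim S'$ if the cubes $S,S'$ have the same size and intersecting closures.
Assign each term $t(I,J)$ to the smallest pair $S\sim S'$ with $S\supseteq I$ and
$S'\supseteq J$, and let $u(S,S')$ be the sum of the terms so assigned. For
$S\sim S'$ in $\sD_j$, define $\tilde k$ on $S'\times S$ as follows. If
$R\subset S$ and $R'\subset S'$ belong to $\sD_{j-1}$, then on $R'\times R$ it
equals $k$ when $R\not\sim R'$, and the average of $k$ over $R'\times R$ when
$R\sim R'$. Let $a_{S,S'}$ be $\tilde k$ minus its average on $S'\times S$,
extended by zero. The properties of the $\theta_i$ give
\[
 u(S,S')=\iint_{S'\times S}\tilde k\sum_{i\le j}\theta_i=\iint a_{S,S'}\Theta_Q
\]
for every cube $Q\supseteq S\cup S'$ of the system.

Call $S\in\sD_j$ \emph{good} if all $S'\sim S$ lie in its ancestor
$S^{(2)}\in\sD_{j+2}$. For a fixed index $m$ of $S$, this event has probability
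$2^{-n}$ and depends on $\omega_j,\omega_{j+1}$, whereas $u(S,S')$ depends on the
$\omega_i$ with $i<j$. Therefore
\[
 \E_\omega\sum_{S\sim S'}u(S,S')=2^n\,\E_\omega\sum_Q\iint a_Q\Theta_Q,\qquad
 a_Q:=\sum_{\substack{S\text{ good}\\ S^{(2)}=Q}}\sum_{S'\sim S}a_{S,S'},
\]
with $a_Q=0$ for the boxes that are not of the form $S^{(2)}$.

We have $\|\phi_Q(y)\|\lesssim A$ by the size condition and \eqref{eq:cubes}. Given
a box $I$, let $\tilde I$ be the smallest cube of the system containing it. Let
$Q\supseteq\tilde I$ have side $2^i\ell(\tilde I)$ with $i\ge3$, and let
$y,y'\in I$. Then $a_Q(x,y)-a_Q(x,y')$ is either $0$ or $k(x,y)-k(x,y')$, and it
vanishes unless $x\in2^{i+2}\tilde I\setminus2^{i-2}\tilde I$. The same holds with
the variables interchanged. Thus
\[
 \|\phi_Q(y)-\phi_Q(y')\|\le\sum_{j=i-2}^{i+1}\int_{[0,1)^n}
 \Omega_j(\tilde I;\lfloor y\rfloor+v,\lfloor y'\rfloor+v)\ud v .
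\]
So the hypothesis of (a) holds with $C_n(A+H)$ in place of $1$, and that of (b)
with $C_n(A+H^*)$. Summing over $Q_0\in\sD_N$ and letting $N\to\infty$ proves parts
(a) and (b) of the theorem. If $T=T^*$, then $k$ is symmetric, so $\theta_j$ may be
replaced throughout by its symmetrisation. This gives part (c).
\end{proof}

From now on all boxes lie in $Q_0$. Rescaling the measure and the $a_Q$, we assume
$|Q_0|=1$, and write $\E=\int_{Q_0}$. We may also assume $\cN>0$.

\section{Convex functions and clocks}\label{sec:convex}

For a function $\Phi$ on $X\times X^*$, put
$\Delta_\zeta\Phi(u):=\Phi(u+\zeta)+\Phi(u-\zeta)-2\Phi(u)$. We write
$\zeta^i=(\xi^i,\eta^i)$.

\begin{lemma}
There is a continuous convex function $\Phi$ with $0\le\Phi\le8\beta^2F$ and
\begin{equation}\label{eq:four}
 4|\pair{\xi^1}{\eta^2}|\le\Delta_{\zeta^1}\Phi(u)+\Delta_{\zeta^2}\Phi(u)
 \qquad\text{for all }u,\zeta^1,\zeta^2.
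\end{equation}
There is also a continuous convex function $\Phi_1$ with $0\le\Phi_1\le8\beta F$
that satisfies \eqref{eq:four} whenever $\zeta^1=\zeta^2$.
\end{lemma}

\begin{proof}
Consider finite martingales starting at $u$, with differences
$\varepsilon_m\zeta_m^{\delta_m}$ and last value $u_\infty$. Here
$\varepsilon_m\in\{\pm1\}$ and $\delta_m\in\{1,2\}$ are independent and uniform,
and $\zeta_m^1,\zeta_m^2$ are predictable. Let
$G:=\E\sum_m|\pair{\xi_m^1}{\eta_m^2}|$, and let $s_m$ be the sign of the $m$th
pairing. Then $G=2\E\pair{\tilde\xi}{\tilde\eta}$, where
\[
 \tilde\xi:=\sum_ms_m1_{\{\delta_m=1\}}\varepsilon_m\xi_m^{\delta_m},\qquad
 \tilde\eta:=\sum_m\varepsilon_m\eta_m^{3-\delta_m}.
\]
If $\delta_m$ is revealed before $\varepsilon_m$, then $\tilde\xi$ is a predictable
transform of the first component. Next, $\varepsilon_m$ and
$\varepsilon_m':=(-1)^{\delta_m-1}\varepsilon_m$ are independent signs, and
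\[
 \varepsilon_m\eta_m^{\delta_m}
 =\tfrac12\varepsilon_m(\eta_m^1+\eta_m^2)+\tfrac12\varepsilon_m'(\eta_m^1-\eta_m^2).
\]
Changing the sign of the last term turns the second component into $\tilde\eta$,
which is thus also a transform. Subtracting the initial values costs a factor $2$
in each norm, so $G\le8\beta^2\E F(u_\infty)$ by Young's inequality.

Let $\Phi(u)$ be the infimum of $8\beta^2\E F(u_\infty)-G$ over these martingales.
Then $0\le\Phi\le8\beta^2F$. Taking one step, and continuing almost optimally from
each of its four endpoints, gives \eqref{eq:four}. In particular $\Phi$ is midpoint
convex. Being locally bounded, it is convex and continuous. For $\Phi_1$, allow
only $\zeta_m^1=\zeta_m^2$. Then $\tilde\eta$ requires no transform, which saves
one factor $\beta$.
\end{proof}

Suppose that $\Psi\ge0$ is convex, satisfies \eqref{eq:four}, and vanishes at $u$.
Apply \eqref{eq:four} at $u+(\zeta^1+\zeta^2)/3$ with the increments $\zeta^i/3$.
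The four resulting points lie in the convex hull of $u,u+\zeta^1,u+\zeta^2$, and
convexity gives
\begin{equation}\label{eq:three}
 |\pair{\xi^1}{\eta^2}|\le3\Psi(u+\zeta^1)+3\Psi(u+\zeta^2).
\end{equation}

\begin{lemma}\label{lem:para}
Let $\Psi\ge0$ be continuous and convex, satisfy \eqref{eq:four}, and vanish at
$0$. Let $u_m=(\xi_m,\eta_m)$ and $b_m\in\R$ be finite martingales for a dyadic
filtration, with $V_m:=\E_m\sum_{l>m}(db_l)^2\le1$. Then
\[
 \E\sum_m|db_m|\big(|\pair{\xi_{m-1}}{d\eta_m}|+|\pair{d\xi_m}{\eta_{m-1}}|\big)
 \lesssim\E\Psi(u_\infty).
\]
\end{lemma}

\begin{proof}
The function $\Psi^\sharp(u,t):=t\Psi(u/t)$, $t>0$, is jointly convex, and it is
nonincreasing in $t$. Let $Y_m:=1+V_m-V_m^2/4\in[1,2]$. Consider one step, in which
\[
 u\to u\pm\zeta,\qquad b\to b\pm\delta,\qquad V\to V-\delta^2\pm v,\qquad
 Y\to Y-\kappa\pm\upsilon,
\]
and write $u=(\xi,\eta)$, $\zeta=(d\xi,d\eta)$. Direct computation gives
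$\delta^2/2+v^2/4\le\kappa<1$ and $|\upsilon|\le|v|$. Hence
$|\delta|,|\upsilon|\le2\rho$, where $\rho:=\sqrt\kappa$.

For $r\in[0,4]$, put $t_r:=Y-\kappa+r$ and $\psi:=\Psi^\sharp(u,\cdot)$. The
expected increment of $\Psi^\sharp(u_m,Y_m+r)$ in this step is
\[
 G(r)=C(r)+\psi(t_r)-\psi(t_r+\kappa),\qquad
 C(r):=\tfrac12\Delta_{(\zeta,\upsilon)}\Psi^\sharp(u,t_r)\ge0.
\]
Let $R(r):=\Delta_\rho\psi(t_r)$ for $r\in[3,4]$. As $\psi$ is convex and
nonincreasing, we have, with either one-sided derivative,
\[
 \int_3^4R(r)\ud r\le\rho^2|\psi'(t_2)|
 \le\int_0^1\big(\psi(t_r)-\psi(t_r+\kappa)\big)\ud r .
\]

Fix $r\in[3,4]$ and $t=t_r\in[4,6]$. Let $\tilde\Psi$ be $\Psi$ minus a supporting
affine function at $u/t$. This changes $\Psi^\sharp$ by a linear function, so
\[
 \tilde\Psi\Big(\frac u{t+\rho}\Big)\le R(r),\qquad
 \tilde\Psi\Big(\frac{u+\zeta}{t+\upsilon}\Big)\le2C(r).
\]
These two points differ from $u/t$ by $-\rho u/(t(t+\rho))$ and by
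$(\zeta-\upsilon u/t)/(t+\upsilon)$. Thus \eqref{eq:three} gives
\[
 \rho|\pair{\xi}{d\eta-\upsilon\eta/t}|+\rho|\pair{d\xi-\upsilon\xi/t}{\eta}|
 +\rho^2|\pair{\xi}{\eta}|\lesssim C(r)+R(r).
\]
Integrating over $r\in[3,4]$, we get
$|\delta|(|\pair{\xi}{d\eta}|+|\pair{d\xi}{\eta}|)\lesssim\int_0^4G(r)\ud r$. For
each $r$, the expected sum of the $G(r)$ over all steps is at most
$\E\Psi^\sharp(u_\infty,Y_\infty+r)\le\E\Psi(u_\infty)$.
\end{proof}

With $\Psi=\Phi$ and the martingale of $z$, this proves
Proposition~\ref{prop:model}(d), because $V_m\lesssim\|b\|_{\BMO}^2$ by the
John--Nirenberg inequality.

A \emph{cut} of a box $L$ is a partition $\tau$ of $L$ into boxes, and $[L,\tau)$
denotes the set of boxes $R\subseteq L$ that strictly contain a member of $\tau$. A
\emph{clock} is a function $\sigma$ on boxes such that $\sigma(Q_0)=0$ and
$\sigma(R_\pm)=\sigma(R)+e(R)$ for the two children $R_\pm$ of $R$, where
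$e(R)\ge0$. Let $\sigma_\infty$ be the function given by its values on cells, and
$\|\sigma\|:=\E\sigma_\infty=\sum_Re(R)|R|$. The clock \emph{pays for} a function
$\Gamma\ge0$ on segments if, for every $L$ and every cut $\tau$ of $L$,
\begin{equation}\label{eq:pay}
 \sum_{I\in\tau}\Gamma(L,I)|I|\le\sum_{R\in[L,\tau)}e(R)|R|
 =\sum_{I\in\tau}\big(\sigma(I)-\sigma(L)\big)|I|.
\end{equation}

\begin{lemma}\label{lem:cost}
There is a function $\Gamma_0\ge|\Pi|+|\Pi'|$, paid for by a clock with
$\|\sigma\|\lesssim\beta^2\cN$, such that
\[
 |\Theta_Q(J,I)|\le\Gamma_0(Q,I)+\Gamma_0(Q,J).
\]
There is also a function $\Gamma_1$, paid for by a clock with
$\|\sigma\|\lesssim\beta\cN$, such that
$|\Theta_Q(J,I)+\Theta_Q(I,J)|\le\Gamma_1(Q,I)+\Gamma_1(Q,J)$.
\end{lemma}

\begin{proof}
Let $\Phi_L$ be $\Phi$ minus a supporting affine function at $z_L$, and let
$e(R):=\frac12\Delta_{z_{R,R_+}}\Phi(z_R)$. By telescoping, this clock pays for
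$\Phi_L(z_I)$ and has $\|\sigma\|\le\E\Phi(z)\le8\beta^2\cN$. Apply
Lemma~\ref{lem:para} on $L$ with $\Psi=\Phi_L(z_L+\cdot)$, with the martingale of
$z-z_L$ stopped at $\tau$, and with the martingale $b$ whose last value is the sign
of $\Pi(L,I)$ on $I\in\tau$. This shows that a constant multiple of the clock pays
for $|\Pi|$, and similarly for $|\Pi'|$. By \eqref{eq:three}, we may take
$\Gamma_0(L,I):=3\Phi_L(z_I)+|\Pi(L,I)|+|\Pi'(L,I)|$.

For the second claim, put $[f,g](Q,I):=\sum_m\pair{f_{I_{m-1},I_m}}{g_{I_{m-1},I_m}}$,
summed along the chain from $Q$ to $I$. Since
$\pair{f_{Q,I}}{g_{Q,I}}=(\Pi+\Pi'+[f,g])(Q,I)$, we have
\[
 \Theta_Q(J,I)+\Theta_Q(I,J)=[f,g](Q,I)+[f,g](Q,J)-\pair{f_I-f_J}{g_I-g_J}.
\]
Define the clock and $\Phi_{1,L}$ as above, using $\Phi_1$. By \eqref{eq:four},
$|[f,g](Q,I)|\le\sigma(I)-\sigma(Q)$. By \eqref{eq:four} at $(z_I+z_J)/2$, the last
pairing is at most $2\Phi_{1,Q}(z_I)+2\Phi_{1,Q}(z_J)$ in absolute value. So three
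times this clock pays for $\Gamma_1(L,I):=|[f,g](L,I)|+2\Phi_{1,L}(z_I)$.
\end{proof}

\section{Estimating the expansions: the quadratic and linear bounds}

The regularity of $a_Q$ is known in each variable separately, after integration in
the other one. The next lemma splits $\iint a_Q\Theta_Q$ accordingly. Superscripts
indicate the variable in which an operator acts.

\begin{lemma}\label{lem:split}
Let $\{Q\}=\tau_0,\tau_1,\dots,\tau_S$ be successively finer cuts of $Q$, with
conditional expectations $\sE_s$ and differences $d_s:=\sE_s-\sE_{s-1}$. Let $a_Q$
be constant on products of members of $\tau_S$. Let $D_s\ge0$ be constant on the
members of $\tau_s$, with $D_0=0$, and suppose that
$|\sE_r^x\sE_s^y\Theta|\le D_r(x)+D_s(y)$ for $0\le r,s\le S$. Then
\[
 \Big|\iint a_Q\Theta\Big|\lesssim\sum_{s=1}^S\int_QU_s\|d_s\phi_Q\|,\qquad
 U_s:=\sum_{r=1}^s(D_r+\sE_{r-1}D_r).
\]
\end{lemma}

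\begin{proof}
Since $\sE_0^x\sE_0^y\Theta=0$, the marginal $\sE_0^x\Theta$ contributes
$\sum_s\iint(d_s^ya_Q)\sE_s^y\sE_0^x\Theta$, which is bounded by
$\sum_s\int D_s\|d_s\phi_Q\|$. The other marginal is similar. We may therefore
assume that both marginals vanish, at the cost of a factor $2$ in the hypothesis,
which we absorb in $D_s$. Let
\[
 V_s:=\max\Big\{\max_{r\le s}D_r,\ \sum_{r=1}^s\sE_{r-1}D_r\Big\}\le U_s.
\]
In $\iint a_Q\Theta=\sum_{r,s\ge1}\iint(d_r^xd_s^ya_Q)(d_r^xd_s^y\Theta)$, the part
where $V_r(x)\le V_s(y)$ equals
\[
 \sum_s\iint(d_s^ya_Q)\sum_rd_r^x\big[1_{\{V_r(x)\le V_s(y)\}}d_r^xd_s^y\Theta\big].
\]
It suffices to bound the inner sum by $CV_s(y)$. The part where $V_s(y)<V_r(x)$ is
treated in the same way, with the variables interchanged and strict inequalities.

Fix $s$ and $y$, and put $\lambda:=V_s(y)$ and
$G_r:=\sE_r^xd_s^y\Theta(\cdot,y)$. This is a martingale with $G_0=0$ and
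$|G_r|\le2\lambda+2D_r$. The inner sum is
\[
 \sum_r1_{\{V_r\le\lambda\}}dG_r-\sum_r\sE_{r-1}\big[1_{\{V_r\le\lambda\}}dG_r\big].
\]
The first sum telescopes and is bounded by $4\lambda$. For the second, write
$\{V_r\le\lambda\}=\Sigma_r\cap\{D_r\le\lambda\}$, where the set
$\Sigma_r:=\{V_{r-1}\le\lambda,\ \sum_{i\le r}\sE_{i-1}D_i\le\lambda\}$ is a union
of members of $\tau_{r-1}$. Since $\sE_{r-1}dG_r=0$, the $r$th term has absolute
value
\[
 1_{\Sigma_r}\big|\sE_{r-1}[1_{\{D_r>\lambda\}}dG_r]\big|\le8\cdot1_{\Sigma_r}\sE_{r-1}D_r .
\]
These bounds add up to at most $8\lambda$.
\end{proof}

We can now prove Proposition~\ref{prop:model}(b). If $\alpha_Q(Q)=0$, then $a_Q$ is
constant and $\iint a_Q\Theta_Q=0$. Otherwise, let $\tau_s$ consist of the maximal
boxes $I\subseteq Q$ with $\alpha_Q(I)\le2^{-s}\alpha_Q(Q)$. For large $s$, the
function $a_Q$ is constant on products of these. Moreover,
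$\|d_s\phi_Q\|\le2^{1-s}\alpha_Q(Q)$, and $R\in[Q,\tau_s)$ exactly when
$\alpha_Q(R)>2^{-s}\alpha_Q(Q)$. Apply Lemma~\ref{lem:split} with
$D_s:=\Gamma_0(Q,I)$ on $I\in\tau_s$. By \eqref{eq:pay},
\[
 \Big|\iint a_Q\Theta_Q\Big|\lesssim\alpha_Q(Q)\sum_s2^{-s}\int_QD_s
 \le2\sum_{R\subseteq Q}\alpha_Q(R)e(R)|R|.
\]
The sum over $Q$ is $\lesssim\|\sigma\|\lesssim\beta^2\cN$. The same argument with
$\Gamma_1$ proves (c).

\section{Comparing increments in different boxes}\label{sec:compare}

It remains to prove Proposition~\ref{prop:model}(a). For this we need to pair
increments of $f$ and $g$ along segments that start at different boxes. In this
section, implicit constants may depend on $p$ and $X$.

\begin{lemma}\label{lem:compare}
There are $q=q(p,X)\ge2$, a function $\Gamma\ge|\Pi|+|\Pi'|$, and a clock $\sigma$
paying for $\Gamma$, with $e>0$ and $\|\sigma\|\lesssim\cN$, such that
\begin{multline}\label{eq:compare}
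 2^j\big(|\pair{f_{L_1,I_1}}{g_{L_2,I_2}}|+|\pair{f_{L_2,I_2}}{g_{L_1,I_1}}|\big)\\
 \le2^{jq}\Gamma(L_1,I_1)+\Gamma(L_2,I_2)+\sigma(L_1)+\sigma(L_2)-2\sigma(Q)
\end{multline}
for all integers $j\ge0$, all segments $(L_i,I_i)$, and all boxes
$Q\supseteq L_1\cup L_2$.
\end{lemma}

\begin{proof}
We use a theorem of Maurey and Pisier \cite{MP} (see also
\cite[Section 7.2]{HNVW}). If $X$ has finite cotype $q_0$, and $v_i$ are
independent copies of a symmetric variable $v\in L^r$ with $r>\max\{q_0,p\}$, then
\begin{equation}\label{eq:MP}
 \Big\|\sum v_i\xi_i\Big\|_{L^p}\le C\Big\|\sum\varepsilon_i\xi_i\Big\|_{L^p}
\end{equation}
for all finite sequences $\xi_i\in X$, where the $\varepsilon_i$ are independent
random signs. Choose $r$ suitable for both $(X,p)$ and $(X^*,p')$. Let $q:=r+1$,
and let $|v|=2^j$ with probability $c2^{-jq}$, $j\ge0$.

Call a family of weights $w(L,\tau)\ge0$, indexed by boxes $L$ and cuts
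$\tau\ne\{L\}$ of $L$, \emph{admissible} if
$\sum_{(L,\tau):\,R\in[L,\tau)}w(L,\tau)\le1$ for every $R$. Put
\[
 w(\Gamma):=\sum_{L,\tau}w(L,\tau)\sum_{I\in\tau}\Gamma(L,I)|I|.
\]
We claim that for each admissible $w$ there are $\Gamma\ge0$, vanishing on the
segments $(L,L)$, and a clock $\sigma$ that satisfy \eqref{eq:compare} and
$\|\sigma\|+w(\Gamma)\le C\cN$.

The claim implies the lemma. Indeed, the pairs $(\Gamma,\sigma)$ with
\eqref{eq:compare} and $\|\sigma\|\le C\cN$ form a convex set, the admissible
weights form a compact convex set, and $w(\Gamma)$ is bilinear. By the minimax
theorem, one such pair has $w(\Gamma)\le2C\cN$ for all admissible $w$. Maximising
$w(\Gamma)$ is a finite linear programme. Its dual provides $e'\ge0$ with
$\sum_Re'(R)|R|\le2C\cN$ such that \eqref{eq:pay} holds with $e'$. We add this
clock to $\sigma$, then add $\Gamma_0$ and its clock, and finally add a small
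positive constant to every $e(R)$.

To prove the claim, attach independent random variables $\tau_L,v_L,v_L'$ to each
box $L$ other than a cell, and denote their expectation by $\E'$. Here $v_L,v_L'$
are copies of $v$, and $\tau_L$ equals $\tau$ with probability $w(L,\tau)/4$ and is
void otherwise. We define \emph{free} boxes and vectors $Z_L\in X\times X^*$ from
the top down. The box $Q_0$ is free and $Z_{Q_0}=0$. If $L$ is free and $\tau_L$ is
void, then its children are free and inherit the value $Z_L$. If $L$ is free and
$\tau_L=\tau$, then each $I\in\tau$ is free, with
\[
 Z_I:=Z_L+(v_Lf_{L,I},\,v_L'g_{L,I}),
\]
while the boxes strictly between $L$ and $\tau$ are not free and have the value
$Z_L$. Both $Z_L$ and the freedom of $L$ depend only on the variables of the strict
ancestors of $L$. By admissibility, each box is free with probability at least
$3/4$.

Put $m(L):=\E'\Phi(Z_L)$. Given all the $\tau_L$, the increments of $Z$ along any
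chain are independent and symmetric. By Jensen's inequality, $m$ is nondecreasing
down every chain, and
\begin{equation}\label{eq:mid}
 \E'\Phi\big(\tfrac12(Z_{L_1}+Z_{L_2})\big)\ge m(Q),\qquad L_1\cup L_2\subseteq Q.
\end{equation}
Let $m_\infty$ be the function given by $m$ on cells. Use $\Phi\le8\beta^2F$, and
replace the $v_L,v_L'$ by signs by means of \eqref{eq:MP}. For fixed signs and
fixed $\tau_L$, the two components of $Z$ are then predictable transforms of $f$
and $g$. Hence $\E m_\infty\lesssim\cN$. Define
\begin{align*}
 e(R)&:=\max_\pm m(R_\pm)-m(R),\\
 \gamma(L,I)&:=\E'\,1_{\{L\text{ free}\}}
 \big[\Phi\big(Z_L+(v_Lf_{L,I},v_L'g_{L,I})\big)-\Phi(Z_L)\big]\ge0 .
\end{align*}
Telescoping gives $\|\sigma\|\le2\E m_\infty$ and $w(\gamma)=4\E m_\infty$. By
Jensen's inequality in $v_L'$ and the symmetry of $v_L$,
\begin{equation}\label{eq:gamma}
 \E'\,1_{\{L\text{ free}\}}\Delta_{(2^jf_{L,I},0)}\Phi(Z_L)\lesssim2^{jq}\gamma(L,I),
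\end{equation}
and likewise with the increment $(0,2^jg_{L,I})$.

For $u=\frac12(u_1+u_2)$ and $\mathcal J:=\Phi(u_1)+\Phi(u_2)-2\Phi(u)\ge0$,
convexity gives $\Delta_{\zeta/2}\Phi(u)\le\frac12\Delta_\zeta\Phi(u_i)+\mathcal J$
for $i=1,2$. Hence \eqref{eq:four} at $u$ implies
\[
 |\pair{\xi}{\eta}|\le\tfrac12\Delta_{(\xi,0)}\Phi(u_1)
 +\tfrac12\Delta_{(0,\eta)}\Phi(u_2)+2\mathcal J .
\]
Take $u_i=Z_{L_i}$, $\xi=2^jf_{L_1,I_1}$ and $\eta=g_{L_2,I_2}$. Integrate over the
event that both $L_i$ are free, which has probability at least $1/2$. By
\eqref{eq:mid},
\[
 \E'\mathcal J\le m(L_1)+m(L_2)-2m(Q)\le\sigma(L_1)+\sigma(L_2)-2\sigma(Q).
\]
Together with \eqref{eq:gamma}, and the same argument with $f$ and $g$
interchanged, this proves \eqref{eq:compare} for constant multiples of $\gamma$ and
$\sigma$.
\end{proof}

\section{A gain of integrability from H\"ormander's condition}\label{sec:gain}

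Let $\sigma$ be any clock with $e>0$. For $t\ge0$, let $I_t(x)$ be the smallest box
containing $x$ with $\sigma\le t$. These boxes form a cut of $Q_0$, which generates
a $\sigma$-algebra $\sG_t$ with conditional expectation $\E_t$. For $t<0$, let
$\sG_t$ be trivial. Extend $\phi_Q$ by zero outside $Q$, and put
\[
 o_Q(t):=1_{\{t\ge\sigma(Q)\}}\|\phi_Q-\E_t\phi_Q\|.
\]
This function vanishes at $y$ unless $Q\supseteq I_t(y)$, and it vanishes if
$I_t(y)$ is a cell. Averaging the hypothesis of Proposition~\ref{prop:model}(a)
over $y'\in I_t(y)$, we obtain the pointwise bound
\begin{equation}\label{eq:point}
 \sum_Qo_Q(t)\le1_{\{0\le t<\sigma_\infty\}}.
\end{equation}
In particular, $\sum_Q\int_\R\E o_Q(t)\ud t\le\|\sigma\|$.

For an interval $P=[t,t+h)$, write $Q\prec P$ if $2h\le t-\sigma(Q)<5h$, and put
$O_P:=\sum_{Q\prec P}o_Q(t)$.

\begin{lemma}\label{lem:gain}
For each $P=[t,t+h)$ with $t\in\R$ and $h\in2^{\Z}$, let $\lambda_P\ge0$ be
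$\sG_{t+h}$-measurable, Borel in $t$, and satisfy $\E_t\lambda_P^2\le1$. Then
\[
 \sum_{h\in2^{\Z}}\int_\R\E\big[\lambda_{[t,t+h)}O_{[t,t+h)}\big]\ud t\lesssim\|\sigma\|.
\]
\end{lemma}

\begin{proof}
Let $\Lambda\ge4$ be a power of two. It suffices to prove the estimate, with an
extra factor $\log\Lambda$, for $\sG_{t+h}$-measurable functions $\vartheta_P$ such
that
\[
 \tfrac12\le\vartheta_P\le\Lambda,\qquad\E_t\vartheta_P=1.
\]
Indeed, $\lambda_P\le4+\sum_{j\ge2}2^{1-j}\chi_j$, where
$\chi_j:=4^j1_{\{\lambda_P>2^j\}}$ has $\E_t\chi_j\le1$. Also
$\chi_j\le2\vartheta_P$ for $\vartheta_P:=1+\frac12(\chi_j-\E_t\chi_j)$, which is
of the above form with $\Lambda=4^j$.

Let $M:=4\Lambda^3$. At the cost of the factor $\log_2M$, and by monotone
convergence, we may restrict $h$ to a finite progression $h_s=h_0M^s$, $0\le s<S$.
We shall average \eqref{eq:point} over $t$ against a random weight that reproduces
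the factors $\vartheta_P$ on all these scales at once.

\emph{The weight.} Fix $t_0\in[0,h_S)$, and partition $\R$ into the \emph{blocks}
$t_0+h_s(m+[0,1))$, for each $0\le s\le S$. For a block $B$, let $B^{(j)}$ be its
$j$th ancestor, and put
\[
 b(B):=\sup B+|B|,\qquad P(B):=[b(B),b(B)+|B|).
\]
Let $B_1,\dots,B_M$ be the children of a block, from left to right. Call $B_i$
\emph{active} if $i>M/2$. Put $\vartheta_i:=\vartheta_{P(B_i)}$ if $B_i$ is active,
and $\vartheta_i:=1$ otherwise. Define
\[
 u_{B_i}:=\frac{M\vartheta_i}{i}\prod_{l=i+1}^M\Big(1-\frac{\vartheta_l}{l}\Big).
\]
(These are $M$ times the selection probabilities in reservoir sampling.) We have
$0\le u_{B_i}\le2\Lambda$. Since $\vartheta_1=1$, telescoping gives
$\sum_iu_{B_i}=M$ pointwise. Each $\vartheta_i$ has conditional mean $1$ at the
time $b(B_i)$ and is determined at the time $b(B_i)+|B_i|$, which is $b(B_{i+1})$
if $i<M$. As $\prod_{l=i+1}^M(1-1/l)=i/M$, it follows that
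\begin{equation}\label{eq:u}
 \E_{b(B)}u_B=1,\qquad u_B\text{ is }\sG_{b(B^{(1)})}\text{-measurable}.
\end{equation}
Let $u(t)$ be the product of the $u_B$ over the blocks $B\ni t$ with $|B|<h_S$. By
\eqref{eq:u}, $\E_tu(t)=1$. Since $\{\sigma_\infty>t\}\in\sG_t$, \eqref{eq:point}
gives $\sum_Q\int\E[u(t)o_Q(t)]\ud t\le\|\sigma\|$.

If $B$ is active and $Q\prec P(B)$, then
$\inf B^{(1)}<\inf B-3|B|<\sigma(Q)\le\inf B$. So for a fixed $Q$, no two such
blocks are nested, and hence they are disjoint. Thus
\begin{equation}\label{eq:budget}
 \sum_{B\text{ active}}\ \sum_{Q\prec P(B)}\int_B\E[u(t)o_Q(t)]\ud t\le\|\sigma\|.
\end{equation}

\emph{A single term.} Fix an active $B$ and $Q\prec P(B)$. Write $h=|B|$,
$b=b(B)$, $\vartheta=\vartheta_{P(B)}$, $\phi_t=\E_t\phi_Q$, and
$c_j:=b+\Lambda^2M^jh$ for $j\ge0$. On $B$ we factor $u(t)=v(t)w$, where $w$
collects the factors of $B$ and its ancestors. Then $v(t)$ is $\sG_b$-measurable,
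and $\int_Bv=h$ pointwise. We have
\begin{equation}\label{eq:w}
 \E_{c_j}w\le(2\Lambda)^{j+1},\qquad\E_{c_0}w\ge\vartheta/2.
\end{equation}
Indeed, $c_j\le b(B^{(j+1)})$, and by \eqref{eq:u} the conditional expectation of
$w$ at the latter time is $u_Bu_{B^{(1)}}\cdots u_{B^{(j)}}$. (If there are fewer
factors, the first bound is trivial.) In particular $\E_{c_0}w=\E_{c_0}u_B$. At the
time $c_0$, the factor $\vartheta$ and at most $\Lambda^2$ of the factors
$1-\vartheta_l/l$ are determined, and the remaining $\vartheta_l$ average to $1$.
Therefore $\E_{c_0}u_B\ge\vartheta(1-2\Lambda/M)^{\Lambda^2}\ge\vartheta/2$.

For $t\in B$ we have
$\|\phi_{c_0}-\phi_b\|\le\|\phi_{c_0}-\phi_t\|+\E_b\|\phi_{c_0}-\phi_t\|$. Since
$\E_b\vartheta=1\le2\vartheta$, this and \eqref{eq:w} give
\begin{align*}
 h\,\E\big[\vartheta\|\phi_{c_0}-\phi_b\|\big]
 &\le3\int_B\E\big[\vartheta v(t)\|\phi_{c_0}-\phi_t\|\big]\ud t
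 \le6\int_B\E\big[u(t)\|\phi_{c_0}-\phi_t\|\big]\ud t\\
 &\le6\int_B\E[u(t)o_Q(t)]\ud t+6h\,\E[w\,o_Q(c_0)].
\end{align*}
Now $o_Q(c_0)\le\sum_j\|\phi_{c_{j+1}}-\phi_{c_j}\|$, and the $j$th term is
$\sG_{c_{j+1}}$-measurable with expectation at most $\E o_Q(c_j)$. Using
\eqref{eq:w} again, and $o_Q(b)\le\|\phi_{c_0}-\phi_b\|+o_Q(c_0)$, we arrive at
\begin{equation}\label{eq:single}
 h\,\E[\vartheta\,o_Q(b)]\le6\int_B\E[u(t)o_Q(t)]\ud t
 +7\sum_{j\ge0}(2\Lambda)^{j+2}h\,\E o_Q(c_j).
\end{equation}

\emph{Summation.} We have $\E o_Q(c_j)\le2\E o_Q(t)$ for $\sigma(Q)\le t\le c_j$.
Therefore
\[
 h\,\E o_Q(c_j)\le\frac4{\Lambda^2M^j}\int_{b+\Lambda^2M^jh/2}^{c_j}\E o_Q(t)\ud t .
\]
The interval of integration lies in $\sigma(Q)+\Lambda^2M^jh\,[\frac12,2]$. For
fixed $Q$ and $j$, the latter intervals are disjoint for different $h$, and at most
three blocks of each length satisfy $Q\prec P(B)$. So the last terms of
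\eqref{eq:single}, summed over $B$ and $Q$, contribute
\[
 \lesssim\sum_{j\ge0}\frac{(2\Lambda)^{j+2}}{\Lambda^2M^j}\sum_Q\int_\R\E o_Q(t)\ud t
 \lesssim\|\sigma\|.
\]
With \eqref{eq:budget}, this gives
$\sum_{B\text{ active}}|B|\,\E[\vartheta_{P(B)}O_{P(B)}]\lesssim\|\sigma\|$. The
average of the left side over $t_0\in[0,h_S)$ is
$\frac12\sum_{s<S}\int\E[\vartheta_{[t,t+h_s)}O_{[t,t+h_s)}]\ud t$.
\end{proof}

\section{Estimating the expansions under H\"ormander's condition}

We now prove Proposition~\ref{prop:model}(a). Implicit constants may depend on $p$
and $X$. Take $\Gamma$, $\sigma$ and $q$ from Lemma~\ref{lem:compare}.

We first define $\lambda_P$ for $P=[t,t+h)$ by a stopping argument of
John--Nirenberg type. Put $\nu(x):=0$ if $t<0$ or $\sigma(I_t(x))\le t-5h$.
Otherwise, let $L_0:=I_t(x)$. Let $L_{i+1}$ be the first box on the chain from
$L_i$ to $I_{t+h}(x)$ with $\Gamma(L_i,L_{i+1})>12h$, or $I_{t+h}(x)$ if there is
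none. Let $\nu(x)$ be the first index with $L_\nu=I_{t+h}(x)$.

The clock advances by less than $6h$ along this chain. By \eqref{eq:pay} and
Markov's inequality, each stage therefore has conditional probability at most $1/2$
of not being the last. Hence $\lambda_P:=(1+2\nu)^q$ is $\sG_{t+h}$-measurable and
satisfies $\E_t\lambda_P^{14}\lesssim1$. A single step $(R,R_\pm)$ of the chain has
$\Gamma(R,R_\pm)\le2e(R)\le12h$, again by \eqref{eq:pay}. Splitting off the last
step of each stage, we thus divide the chain from $I_t(x)$ to $I_{t+h}(x)$ into at
most $\lambda_P^{1/q}$ segments, each with $\Gamma\le12h$.

Note that $O_P=0$ if $|P|>\max\sigma$. Averaging over translations, we deduce from
Lemma~\ref{lem:gain} that some translate $\mathscr P$ of the standard dyadic
intervals of $\R$ satisfies
\begin{equation}\label{eq:grid}
 \sum_{P\in\mathscr P}|P|\,\E[\lambda_P^7O_P]\lesssim\|\sigma\|.
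\end{equation}

Fix a box $Q$ other than a cell. The maximal intervals $P\in\mathscr P$ with
$\inf P-2|P|\ge\sigma(Q)$ partition $(\sigma(Q),\infty)$, and they satisfy
$Q\prec P$. Number them from left to right as $P_r$, $r\in\Z$, in such a way that
$\sup P_0<\sigma(Q)+e(Q)$. Write $h_r=|P_r|$ and $\lambda_r=\lambda_{P_r}$. The
distances from $\sigma(Q)$ to the $P_r$ grow by a factor of at least $6/5$ at each
step, so
\begin{equation}\label{eq:geom}
 h_r\lesssim(5/6)^{s-r}h_s,\qquad r\le s.
\end{equation}
Let $\tau_s$, $s\ge0$, be the cut of $Q$ by the boxes $I_{\sup P_s}(x)$. Then
$\tau_0=\{Q\}$, and $\tau_s$ consists of cells for large $s$. Put
\[
 D_s:=\sum_{r=1}^s(h_rh_s)^{1/2}\lambda_r .
\]

The chain from $Q$ to $I\in\tau_s$ is a concatenation of segments. For each
$1\le r\le s$, at most $\lambda_r^{1/q}$ of them come from $P_r$. These have
$\Gamma\le12h_r$, and their boxes have $\sigma-\sigma(Q)\le6h_r$. Consider two
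segments, possibly on different chains, that come from $P_r$ and $P_{r'}$ with
$h_r\le h_{r'}$. Taking $2^{jq}\le h_{r'}/h_r<2^{(j+1)q}$ in \eqref{eq:compare}, we
bound both pairings of their increments by $Ch_r^{1/q}h_{r'}^{1/q'}$. For
$\gamma\in\{1/q,1/q'\}$, \eqref{eq:geom} gives
\[
 \sum_{r=1}^s\lambda_r^{1/q}h_r^\gamma\le\sum_{r=1}^s(\lambda_rh_r)^\gamma
 \le D_s^\gamma\sum_{r=1}^s(h_r/h_s)^{\gamma/2}\lesssim D_s^\gamma .
\]
Let $I\in\tau_s$ and $J\in\tau_{s'}$. The sum of the absolute values of the
pairings, over all pairs of segments from the chains to $I$ and to $J$, is
therefore
\[
 \lesssim D_s(I)^{1/q}D_{s'}(J)^{1/q'}+D_s(I)^{1/q'}D_{s'}(J)^{1/q}\le D_s(I)+D_{s'}(J).
\]
This bounds $\pair{f_{Q,I}}{g_{Q,J}}$. For $I\subseteq R\subseteq L$ we have the
identity
\[
 \Pi(L,I)=\Pi(L,R)+\Pi(R,I)+\pair{f_{L,R}}{g_{R,I}},
\]
and similarly for $\Pi'$. Iterating it, and using $|\Pi|+|\Pi'|\le\Gamma$ on each
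segment together with the preceding estimate for $J=I$, we get
$|\Pi(Q,I)|+|\Pi'(Q,I)|\lesssim D_s(I)$. Altogether,
\[
 |\Theta_Q(J,I)|\lesssim D_s(I)+D_{s'}(J),
\]
so Lemma~\ref{lem:split} applies.

Since $\sE_{r-1}\lambda_r\lesssim1\le\lambda_r$, \eqref{eq:geom} gives
$U_s\lesssim D_s$. According as $\lambda_r\le(h_s/h_r)^{1/4}$ or not, we have
\[
 (h_rh_s)^{1/2}\lambda_r\le h_s(h_r/h_s)^{1/4}\qquad\text{or}\qquad
 (h_rh_s)^{1/2}\lambda_r\le h_r^2h_s^{-1}\lambda_r^7 .
\]
Hence $U_s\lesssim h_s+\sum_{r=1}^sh_r^2h_s^{-1}\lambda_r^7
\lesssim\sum_{r=1}^sh_r^2h_s^{-1}\lambda_r^7$. For $s\ge r$, the function
$\lambda_r$ is constant on the members of $\tau_r$, and
$d_s\phi_Q=d_s(\phi_Q-\sE_{r-1}\phi_Q)$. Jensen's inequality thus gives
\[
 \int_Q\lambda_r^7\|d_s\phi_Q\|\le2\,\E\big[\lambda_r^7o_Q(\inf P_r)\big].
\]
Summing over $s\ge r$ by \eqref{eq:geom}, we conclude that
\[
 \Big|\iint a_Q\Theta_Q\Big|\lesssim\sum_{r\ge1}h_r\,\E\big[\lambda_r^7o_Q(\inf P_r)\big]
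 \le\sum_{P\in\mathscr P:\,Q\prec P}|P|\,\E\big[\lambda_P^7o_Q(\inf P)\big].
\]
By \eqref{eq:grid}, the sum over $Q$ is $\lesssim\|\sigma\|\lesssim\cN$. This
proves Proposition~\ref{prop:model}(a), and with it Theorem~\ref{thm:main}.

As a consequence, the classical $L^p$ theory extends to UMD spaces with unchanged
hypotheses.

\begin{corollary}\label{cor}
Let $T$ be bounded on $L^2(\R^n)$ with norm $\|T\|_2$. Suppose that it is
represented, for functions with disjoint compact supports, by a kernel that is
locally integrable off the diagonal and has $H<\infty$. Then $T$ is bounded on
$L^p(\R^n;X)$ for all UMD spaces $X$ and all $p\in(1,\infty)$. If
$K(x,y)=k(x-y)$, its norm is at most $C_n\beta_{p,X}^2(\|T\|_2+H)$.
\end{corollary}

\begin{proof}
Here implicit constants depend only on $n$. Let $I$ be the cube with centre $y$ and
side $r/2$. For almost every $x$ with $|x-y|>r$,
\[
 |K(x,y)|\le\frac1{|I|}\int_I|K(x,y)-K(x,y')|\ud y'+\frac{|T1_I(x)|}{|I|}.
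\]
This and its analogue for $T^*$ give $A\lesssim\|T\|_2+H$. The kernel
representation extends to step functions with $fg=0$ by dominated convergence. The
classical $L^\infty\to\BMO$ estimate gives
$\|T1\|_{\BMO}+\|T^*1\|_{\BMO}\lesssim\|T\|_2+H$. So Theorem~\ref{thm:main}(a)
applies.

For a convolution kernel and a cube $I$ of side $\ell$, put
\[
 m_j(v):=\int_{2^{j-2}\ell\le|x|\le2^{j+1}\ell}|k(x)-k(x+v)|\ud x .
\]
Inserting a third point of $I$ by the triangle inequality, and averaging over it,
we find that $\Omega_j(I;y,y')\lesssim\ell^{-n}\int_{|v|\le\ell}m_j(v)\ud v$ for
all $y,y'\in I$. Since $\sum_{j\ge4}m_j(v)\lesssim H$ for $|v|\le\ell$, and
$\Omega_j\lesssim A$ for $j\le3$, we get $H^*\lesssim A+H$. Now apply
Theorem~\ref{thm:main}(b).
\end{proof}

\end{document}
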